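\documentclass[10pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Poi}{Poi}

\begin{document}

\title{Which Finite Group Is the Slowest to Mix?}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $k$ random elements of a finite group $G$ drive a random walk. Wilson conjectured in 1997
that, among groups of order at most $2^d$, the group $\Z_2^d$ has the largest mixing time, to
first order. We prove more: the expected distance from equilibrium on $G$ is at most that on
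$\Z_2^d$, up to an error that tends to $0$ as $d\to\infty$, uniformly in $G$, in $k$ and in the
time. The analysis involves the rank $r(G)$ of the largest elementary abelian $2$-quotient of
$G$. When $k/\log_2|G|\to a\in(1,\infty)$, the undirected walk attains Wilson's bound if and only
if $r(G)\sim\log_2|G|$. When $k\ge\frac54\log|G|$ and $\log k=o(\log|G|)$, the walk has cutoff if
and only if $k-r(G)\to\infty$. Thus $\log_2|G|+\omega(1)$ generators give cutoff in every finite
group. This is optimal, and the previous bound was $2^{14}\log|G|$.
\end{abstract}

\section{Introduction}

Let $G$ be a group of finite order $n$, and let $z_1,\dots,z_k$ be independent uniform elements
of $G$. The \emph{directed walk} $X_t$ starts at the identity and, at rate $1$, is multiplied on
the right by a uniformly chosen $z_i$. The \emph{undirected walk} uses a uniformly chosen
$z_i^{\pm1}$ instead. Statements apply to both unless we say otherwise. Let $\mu_t$ be the law of
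$X_t$ given $z=(z_1,\dots,z_k)$, and put
$$ D_G(t)=\frac12\sum_{x\in G}\Big|\mu_t(x)-\frac1n\Big|, \qquad
\tau=\tau(G,k)=\inf\{t:\E D_G(t)\le 1/2\}. $$
The mixing time is $t_G(\eps)=\inf\{t:D_G(t)\le\eps\}$. Along a family of groups, the walk has
\emph{cutoff} at the deterministic time $T$ if $D_G((1-\eps)T)\to1$ and $D_G((1+\eps)T)\to0$ in
probability, for every $\eps\in(0,1)$. Necessarily $T\sim\tau$. The same notions apply to the
discrete-time walk, which makes one jump per step.

In \cite{W}, Wilson proved cutoff for $\Z_2^d$ and conjectured that no group of order at most
$2^d$ is slower. Corollary \ref{cor:W} below is his conjecture, as formulated in \cite{HOT}. When
$k$ is much larger than $\log n$, general upper bounds go back to Dou and Hildebrand \cite{DH} and
Roichman \cite{R}. When $k$ is proportional to $\log n$, Pak \cite{P} and Hildebrand \cite{H}
obtained bounds of the right order, with a larger constant. Hermon and Olesker-Taylor \cite{HOT}
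proved the conjecture for nilpotent groups. Zhu \cite{Z} has announced a proof for all groups as
work in preparation, which we have not seen.

The conjecture concerns the leading term of the mixing time, for a restricted range of $k$. Our
main result compares the distances themselves, also inside the cutoff window, and has no
restriction on $k$.

\begin{thm}\label{thm:main}
There is a sequence $\eps_d\to0$ such that for every group $G$ with $|G|\le2^d$, every $k\ge1$
and every $t\ge0$,
$$ \E D_G(t)\le \E D_{\Z_2^d}(t)+\eps_d . $$
\end{thm}

Aldous and Diaconis \cite{AD} conjectured that every group has cutoff when $k/\log n\to\infty$
and $\log k=o(\log n)$. Zhu \cite[Theorem 1.2]{Z} proved this: if $k\ge2^{14}\log n$ and
$\log k=o(\log n)$, then both walks have cutoff, at the same time in continuous and in discrete
time. We find how many generators are really needed. Let $r(G)$ be the largest $r$ such that
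$\Z_2^r$ is a quotient of $G$.

\begin{thm}\label{thm:cutoff}
Let $n\to\infty$, $k\ge\frac54\log n$ and $\log k=o(\log n)$. The following are equivalent:
\begin{enumerate}
\item[(a)] $k-r(G)\to\infty$;
\item[(b)] $z_1,\dots,z_k$ generate $G$ with high probability;
\item[(c)] the walk has cutoff.
\end{enumerate}
When they hold, the discrete-time walk also has cutoff at $\tau$.
\end{thm}

Since $r(G)\le\log_2n$ and $\frac54\log n<\log_2 n$, the condition $k-\log_2n\to\infty$ suffices
for every group. The groups $\Z_2^d$ show that it cannot be weakened.

\begin{cor}[Wilson's conjecture]\label{cor:W}
Let $n\to\infty$, $n\le2^d$, $k-\log_2n\to\infty$ and $\log k=o(\log n)$. For all
$\eps,\eps'\in(0,1)$, with high probability $t_G(\eps)\le(1+o(1))\,t_{\Z_2^d}(\eps')$, in
continuous and in discrete time.
\end{cor}

We also determine the extremal groups. Let $h(p)=-p\log p-(1-p)\log(1-p)$. For $a>1$, let $c_a$
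be the solution of $h\big((1-e^{-2c})/2\big)=(\log2)/a$.

\begin{thm}\label{thm:rigid}
Let $n\to\infty$ and $k/\log_2n\to a\in(1,\infty)$. Then $\limsup\tau/k\le c_a$. For the
undirected walk, $\tau/k\to c_a$ if and only if $r(G)/\log_2n\to1$.
\end{thm}

One case of Theorem \ref{thm:main} uses an argument from Yadin's treatment of random decompositions \cite{Y}. Two products of random
elements may share a factor, but conditioning on it makes their correlation computable in any
group, and two moments then locate the transition. This argument handles short walks
(Proposition \ref{prop:short}). A long walk uses each generator many times. The main new step is
a coupling (Proposition \ref{prop:couple}) that moves all the randomness seen by $\Z_2^d$ into a
product in which each factor occurs at most once.

Theorems \ref{thm:main} and \ref{thm:rigid} rest on Lemmas \ref{lem:lower} and \ref{lem:upper}.
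Theorem \ref{thm:cutoff} follows from Lemmas \ref{lem:critical} and \ref{lem:expander}, together
with Zhu's theorem for the range $k\ge2^{14}\log n$. We begin with the properties of $r(G)$.

\section{A Group Invariant}

\begin{dfn}
A \emph{sign character} of $G$ is a homomorphism $G\to\{\pm1\}$. There are $2^r$ of them, where
$r=r(G)$, and they are the characters of the quotient $\Z_2^r$.
\end{dfn}

Throughout, $\rho$ ranges over the irreducible unitary representations of $G$, $d_\rho$ is the
degree, and $\re M=(M+M^*)/2$. For a real function $f$ on $G$ put
$\hat f(\rho)=\sum_xf(x)\rho(x)$. By Cauchy--Schwarz and Plancherel,
\begin{equation}\label{eq:pl}
\Big(\sum_x|f(x)|\Big)^2\le n\sum_xf(x)^2=\sum_\rho d_\rho\|\hat f(\rho)\|_{HS}^2 .
\end{equation}
Let $A_\rho=\frac1k\sum_i\rho(z_i)$. The transform of one jump is $A_\rho$ or $\re A_\rho$. Hence
running the walk for time $s$, or for $s$ discrete steps, multiplies $\hat f(\rho)$ by a matrix of
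operator norm at most
\begin{equation}\label{eq:decay}
\exp\big(-s(1-\|A_\rho\|)\big).
\end{equation}

The next proposition says that, in our range of $k$, only sign characters can decay slowly. It
refines the matrix proof of the Alon--Roichman theorem \cite{AW,LR,CM}, and the gain comes from
the Frobenius--Schur indicator.

\begin{prop}\label{prop:r}
Let $y$ be uniform in $G$.
\begin{enumerate}
\item If $\rho$ is non-trivial, then $\E\rho(y)=0$ and $\E(\re\rho(y))^2=\kappa_\rho I$. Here
$\kappa_\rho=1$ for sign characters, and $0\le\kappa_\rho\le3/4$ otherwise.
\item There is an absolute $\gamma_0>0$ such that if $k\to\infty$ and $k\ge\frac54\log n$, then
with high probability $\|A_\rho\|\le1-\gamma_0$ for all $\rho$ that are not sign characters.
\item If in addition $k-r\ge\delta k$ for a fixed $\delta>0$, then with high probability
$\|A_\rho\|\le1-\gamma$ for all non-trivial $\rho$, where $\gamma=\gamma(\delta)>0$.
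\end{enumerate}
\end{prop}

\begin{proof}
1. The first identity is standard. By Schur's lemma $\E\rho(y^2)=(\iota/d_\rho)I$, where
$\iota\in\{0,\pm1\}$ is the Frobenius--Schur indicator. So $\kappa_\rho=(1+\iota/d_\rho)/2$. This
exceeds $3/4$ only if $\iota=d_\rho=1$, that is, for sign characters.

2. As $\alpha\to\infty$, the functions $\big(e^{\alpha(x-1)}-(4x+3)^2/49\big)_+$ decrease to $0$
on $[-1,1]$. The convergence is uniform by Dini's theorem. Fix $\alpha$ for which the function is
at most $1/63$. If $\rho$ is not a sign character, part 1 gives
$$ \E e^{\alpha(\re\rho(y)-I)}\le\Big(\frac{16\kappa_\rho+9}{49}+\frac1{63}\Big)I\le\frac49I . $$
For each $j$, the $k-1$ summands of $B_j=\sum_{i\ne j}\big(\re\rho(z_j^{-1}z_i)-I\big)$ are
independent copies of $\re\rho(y)-I$. The Golden--Thompson inequality states that
$\tr e^{M+M'}\le\tr(e^Me^{M'})$ for Hermitian $M,M'$. Applying it to one summand at a time, we get
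$\E\tr e^{\alpha B_j}\le d_\rho(4/9)^{k-1}$.

Now $\sum_\rho d_\rho\le n\le e^{0.8k}$ and $4/9<e^{-0.81}$. So the probability that some $B_j$,
for some such $\rho$, has an eigenvalue above $-2\gamma_0k$ is at most
$\frac94ke^{(2\alpha\gamma_0-0.01)k}$. This is $o(1)$ for $\gamma_0=1/(400\alpha)$. Off this event,
$$ A_\rho^*A_\rho=I+k^{-2}\sum_jB_j\le(1-2\gamma_0)I . $$

3. For a non-trivial sign character $\chi$, the $\chi(z_i)$ are independent fair signs. By
Chernoff's bound, for any $\alpha>0$, the probability that $|A_\chi|>1-\gamma$ for some such
$\chi$ is at most $2\cdot2^{r-k}\big((1+e^{-2\alpha})e^{\alpha\gamma}\big)^k$. Take $\alpha$
large, and then $\gamma\le\gamma_0$ small.
\end{proof}

\section{Two Inequalities}

In place of Suen's inequality, which is used in \cite{Y}, we need the following Poisson
approximation \cite{AGG}.

\begin{thm}[Arratia, Goldstein and Gordon]\label{thm:AGG}
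Let $(I_v)$ be finitely many Bernoulli variables. Suppose that each $v$ has a set
$\Gamma_v\ni v$ such that $I_v$ is independent of $(I_w)_{w\notin\Gamma_v}$. Then the total
variation distance between $\sum_vI_v$ and a Poisson variable with the same mean is at most
$$ \sum_v\sum_{w\in\Gamma_v}\E I_v\,\E I_w+\sum_v\sum_{w\in\Gamma_v\setminus\{v\}}\E[I_vI_w] . $$
\end{thm}

We also use the Efron--Stein inequality, in the form given in \cite{St}.

\begin{thm}\label{thm:ES}
Let $F$ be a bounded function of independent variables $\zeta_1,\dots,\zeta_k$, and let $F^{(i)}$
be its value when $\zeta_i$ is replaced by an independent copy. Then
$\Var F\le\frac12\sum_i\E(F-F^{(i)})^2$.
\end{thm}

\section{Preliminaries}

We call the elements of $[k]=\{1,\dots,k\}$ \emph{letters}. Each letter $i$ has an independent
Poisson process $N_i$ of rate $1/k$ on $[0,t]$. Each point carries a sign, which is $+1$ for the
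directed walk and uniform for the undirected walk. Reading all the points in order gives a word,
and $X_t$ is the value of this word at $z$.

Let $\xi_i=|N_i|\bmod2$. The $\xi_i$ are independent Bernoulli variables with mean
$$ p=(1-\theta)/2, \qquad\text{where }\theta=e^{-2t/k}. $$
Let $\beta$ be the law of $\xi=(\xi_1,\dots,\xi_k)$ on $\{0,1\}^k$.

\subsection{Products without repetitions}

For $A\subseteq[k]$, let $z_A$ be the product of the $z_j$, $j\in A$, in increasing order. Let
$S_i(x)$ be the number of sets $A$ of size $i$ with $z_A=x$. Write
$Y_\lambda=\Poi(\lambda)/\lambda$ and $Y_\infty=1$.

\begin{prop}\label{prop:short}
Fix $i\ge1$. If $k\to\infty$ and $\binom ki/n\to\lambda\in(0,\infty]$, then
$nS_i(x)/\binom ki\to Y_\lambda$ in distribution, uniformly in $x$.
\end{prop}

\begin{proof}
If $A\ne A'$ have size $i$, pick $j\in A\setminus A'$. Given all the generators other than $z_j$,
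the element $z_{A'}$ is determined and $z_A$ is uniform. So the events $\{z_A=x\}$ have
probability $1/n$ and are pairwise independent. For $\lambda=\infty$, apply Chebyshev's
inequality. Otherwise apply Theorem \ref{thm:AGG}, with $\Gamma_A$ the family of sets meeting $A$.
Since $|\Gamma_A|\le\frac{i^2}k\binom ki$, the error is $O(i^2\lambda^2/k)$.
\end{proof}

For long walks we show that the parity of a Poisson process can be set by adding or omitting its
first point.

\begin{prop}\label{prop:couple}
For $c>0$ there is a random non-empty finite set $N^+\subset[0,c]$ with the following property.
Put $N^-=N^+\setminus\{\min N^+\}$. Then the member of $\{N^-,N^+\}$ of even size is a rate $1$
Poisson process conditioned to have even size, and likewise for odd size.
\end{prop}

\begin{proof}
Densities are taken with respect to the sum over $j\ge0$ of Lebesgue measure on
$\{s_1<\dots<s_j\}$. The two conditioned processes have the constant densities $1/\cosh c$ on
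even sets and $1/\sinh c$ on odd sets.

For a set $E$ put $s=\min E$, with $s=c$ if $E$ is empty. Give $N^+$ the density
$$ \frac{\sinh(c-s)}{\sinh c\,\cosh c}\ \text{ at even }E, \qquad
\frac{\cosh(c-s)}{\sinh c\,\cosh c}\ \text{ at odd }E . $$
It vanishes at the empty set. The set $E$ belongs to $\{N^-,N^+\}$ when $N^+=E$, or when
$N^+=E\cup\{s'\}$ with $s'<s$. So the even and the odd member have the respective densities
$$ \frac{\sinh(c-s)+\int_0^s\cosh(c-s')\,ds'}{\sinh c\,\cosh c}=\frac1{\cosh c}, \qquad
\frac{\cosh(c-s)+\int_0^s\sinh(c-s')\,ds'}{\sinh c\,\cosh c}=\frac1{\sinh c}. $$
Either identity also shows that the density of $N^+$ has total mass $1$.
\end{proof}

We combine this with the conjugation device used for lazy walks in \cite{P,H}.

\begin{prop}\label{prop:sub}
For $t>0$, the walk can be built from independent variables $z,\omega,\xi,e$, where
$e=(e_1,\dots,e_k)$ are independent signs distributed as above, so that the following holds.
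After a relabelling of the letters determined by $\omega$,
$$ X_t=y_1^{\eta_1}\cdots y_k^{\eta_k}\,v, \qquad \eta_j=e_j\mathbf 1_{\{\xi_j\ne b_j\}} . $$
Here $b\in\{0,1\}^k$ is a function of $\omega$, and $y_1,\dots,y_k,v$ are functions of
$(\omega,z)$. Given $\omega$, the $y_j$ are independent and uniform in $G$.
\end{prop}

\begin{proof}
Apply Proposition \ref{prop:couple} to each letter independently, with $c=t/k$, and rescale time.
Let $\omega$ consist of the sets $N_j^+$ and the signs of the points of $N_j^-$. Give the point
$\sigma_j=\min N_j^+$ the sign $e_j$, and put $b_j=|N_j^-|\bmod2$. Sample $\xi$ from $\beta$, and
let $N_j$ be the member of $\{N_j^-,N_j^+\}$ with parity $\xi_j$. The $N_j$ are independent
Poisson processes, and $\sigma_j\in N_j$ exactly when $\xi_j\ne b_j$.

Relabel so that $\sigma_1<\dots<\sigma_k$. All points of $N_j^-$ come after $\sigma_j$. Hence
$$ X_t=z_1^{\eta_1}w_1z_2^{\eta_2}w_2\cdots z_k^{\eta_k}w_k, $$
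where $w_j$ is a word in $z_1,\dots,z_j$ determined by $\omega$. Put $v_j=w_1\cdots w_{j-1}$,
$y_j=v_jz_jv_j^{-1}$ and $v=v_{k+1}$. The stated product then telescopes to $X_t$. Given $\omega$
and $z_1,\dots,z_{j-1}$, the elements $y_1,\dots,y_{j-1},v_j$ are determined and $y_j$ is uniform.
\end{proof}

\subsection{The measure $\beta$}

Define
$$ \Psi_d(t)=\sum_{\xi}\big(\beta(\xi)-2^{-d}\big)_+=1-\sum_\xi\min\{\beta(\xi),2^{-d}\}. $$

\begin{prop}\label{prop:beta}
\begin{enumerate}
\item $1-\Psi_d(t)\le2^{(k-d)/2}\exp(-k\theta^2/8)$.
\item Let $d\to\infty$ and $k-d\to\infty$, and suppose that $t\to\infty$ or $\log k=o(d)$. Then
$\Pb[\delta<2^d\beta(\xi)<1/\delta]\to0$ for every fixed $\delta\in(0,1)$.
\end{enumerate}
\end{prop}

\begin{proof}
1. Bounding the minimum by the geometric mean gives $2^{-d/2}(\sqrt p+\sqrt{1-p})^k$. Also
$(\sqrt p+\sqrt{1-p})^2=1+\sqrt{1-\theta^2}\le2e^{-\theta^2/4}$.

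2. Passing to subsequences, there are three possibilities.

If $kp$ is bounded, then so is $t$, and hence $\log k=o(d)$. The non-negative variable
$-\log\beta(\xi)$ has mean $kh(p)=O(\log k)=o(d)$, and Markov's inequality applies.

If $k\theta^2$ is bounded, then $\E[2^d\beta(\xi)]=2^{d-k}(1+\theta^2)^k\to0$.

If both tend to infinity, then so does $kp\theta^2\ge\frac14\min\{kp,k\theta^2\}$. The variable
$-\log\beta(\xi)$ is an affine function of $\sum_i\xi_i$, with slope
$\log\frac{1+\theta}{1-\theta}\ge2\theta$. So the event confines this binomial variable to
$O_\delta(1/\theta)$ values, and each value has probability $O(1/\sqrt{kp})$.
\end{proof}

\subsection{The information content}

Put $F_t=\min\{-\log\mu_t(X_t),\log n\}$. This is a function of the generators and of the word.
Zhu \cite{Z} bounded the variance of the information content for walks of at most $k/4096$ steps.
We need every multiple of $k$. The proof below adapts Zhu's idea of using positions of the walk
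as coordinates.

\begin{prop}\label{prop:var}
Fix $K$. If $k\to\infty$, $\log n\le k$ and $\log^2k\le t\le Kk$, then
$\Var F_t=O_K(k\log^{10}k)$.
\end{prop}

\begin{proof}
\emph{Coordinates.} Let $U_1,\dots,U_k$ be uniform in $G$, independent of each other and of
$N=(N_i)$. Call $i$ \emph{single} if $|N_i|=1$. If $i$ is not single, put $z_i=U_i$. For the
single letters, in order of appearance, choose $z_i$ so that the jump by $i$ lands at $U_i$.
Given $N$, the map $U\mapsto z$ is a bijection of $G^k$. So $z$ is uniform and independent of
$N$, and $F_t$ is a function of the independent pairs $\zeta_i=(N_i,U_i)$.

Resample $\zeta_1$, and denote the new objects by primes. Each of $z$ and $z'$ is independent of
$(N,N')$. Since $0\le F_t\le k$, by symmetry and Theorem \ref{thm:ES} it is enough to show that
\begin{equation}\label{eq:diff}
|F_t-F_t'|=O_K(\log^5k)\quad\text{with probability at least }1-5k^{-3}.
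\end{equation}

\emph{Patterns.} Put $L=\log^2k$, and cut $[0,t]$ into cells with lengths in $[L,2L]$. Let
$\mathcal G$ be the event that $|N_1|+|N_1'|\le L$, and that every cell contains at most $4L$
points of the letters $i\ge2$, at least one of which belongs to a single letter. A given cell
misses all these single letters with probability at most $(1-Le^{-K}/k)^{k-1}$. Together with
Poisson tail bounds, this gives $\Pb[\mathcal G^c]\le k^{-3}$ for large $k$.

\emph{Mark} a cell if it, or the preceding cell, meets $N_1\cup N_1'$. Let $S$ consist of the
letter $1$ and the single letters $i\ge2$ that occur in marked cells. On $\mathcal G$, let the
\emph{pattern} $\Pi$ record the marked cells, the two words read in each of them from $N$ and
$N'$, and the set $S$. Off $\mathcal G$, give $\Pi$ one extra value. On $\mathcal G$ there are at
most $2L$ marked cells, and the words have length at most $5L$. So the number $M$ of values of
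$\Pi$ satisfies $\log M=O_K(\log^5k)$.

Let $Q_{\pi,z}$ be the law of the value at $z$ of the word of $N$, conditioned on $\Pi=\pi$.
Define $Q'_{\pi,z}$ in the same way from $N'$. We claim that on $\mathcal G$,
\begin{equation}\label{eq:Q}
Q_{\Pi,z}(X_t)=Q'_{\Pi,z'}(X'_t).
\end{equation}
The two walks start together. Every jump by a letter $i\ge2$ preserves their agreement, and a
jump by a single letter $i\ge2$ restores it. So they agree throughout every unmarked cell. It
follows that $z_i=z_i'$ for $i\notin S$. It also follows that the two walks have the same
increment over each maximal run of marked cells, except for a run ending at $t$. Over that run,
the increments differ by right multiplication by $g=X_t^{-1}X_t'$. If there is no such run, $g=1$.

Now take any pair $(\tilde N,\tilde N')$ with the same pattern as $(N,N')$. In the marked cells
it has the same words as $(N,N')$. In the unmarked cells its two words coincide and avoid $S$.
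Thus the value of $\tilde N'$ at $z'$ is the value of $\tilde N$ at $z$, times $g$. So
$Q'_{\Pi,z'}(xg)=Q_{\Pi,z}(x)$ for all $x$, which proves \eqref{eq:Q}.

\emph{Removing the conditioning.} We have $\mu_t\ge\Pb[\Pi=\pi]\,Q_{\pi,z}$ for every $\pi$. The
values $\pi$ of probability less than $k^{-3}/M$ have total probability at most $k^{-3}$. In the
other direction, given $z$ and $\Pi$ the law of $X_t$ is $Q_{\Pi,z}$, so
$\E[\mu_t(X_t)/Q_{\Pi,z}(X_t)]\le1$. Hence, with probability at least $1-2k^{-3}$,
$$ k^{-3}/M\le\mu_t(X_t)/Q_{\Pi,z}(X_t)\le k^3 . $$
The same holds with primes, and \eqref{eq:diff} follows from \eqref{eq:Q}.
\end{proof}

\section{Bounds on $D_G(t)$}

\subsection{Comparison with $\Z_2^d$}

\begin{lem}\label{lem:lower}
For every choice of generators, $D_G(t)\ge\Psi_{r(G)}(t)$.
\end{lem}

\begin{proof}
Passing to a quotient does not increase the distance, so assume $G=\Z_2^r$. Then $X_t$ is a
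function of $\xi$, and $D_G(t)=\sum_x(\mu_t(x)-2^{-r})_+$. The function $s\mapsto(s-2^{-r})_+$ is
superadditive on $[0,\infty)$, and the claim follows.
\end{proof}

The upper bound is a second moment estimate of the kind used by Erd\H{o}s and R\'enyi \cite{ER},
restricted to typical $\xi$ as in \cite{W,HOT}. In the setting of Proposition \ref{prop:sub}, put
$W=|\{j:\xi_j\ne b_j\}|$. Since $b$ is independent of $\xi$ and $p\le1/2$, the variable $W$
stochastically dominates $\mathrm{Bin}(k,p)$. Let $R=n$ for the directed walk, and
$R=\min\{n,\,2^r+n(3/4)^W\}$ for the undirected walk.

\begin{lem}\label{lem:upper}
For all $t,\delta>0$,
$$ \E D_G(t)\le\Pb[R\,\beta(\xi)>\delta]+\sqrt\delta/2 . $$
\end{lem}

\begin{proof}
The distance is convex and invariant under right translation. So we may fix $\omega$ and bound
the distance for the law of $y_1^{\eta_1}\cdots y_k^{\eta_k}$. Now $W$ and $R$ are functions of
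$\xi$. Let $\mathcal A=\{\xi:R\beta(\xi)\le\delta\}$, and let $\nu$ be the part of this law that
comes from $\xi\in\mathcal A$. For non-trivial $\rho$,
$$ \hat\nu(\rho)=\sum_{\xi\in\mathcal A}\beta(\xi)M_1(\xi_1)\cdots M_k(\xi_k), $$
where $M_j(b_j)=I$, and $M_j(1-b_j)$ is $\rho(y_j)$ or $\re\rho(y_j)$, according to the walk.

By Proposition \ref{prop:r}, the matrix $\E[M_j(s)M_j(s')^*]$ is scalar. It is $0$ if $s\ne s'$,
it is $I$ if $s=s'=b_j$, and it is $\kappa_\rho I$ otherwise. For the directed walk, read
$\kappa_\rho=1$. Expand $\tr\hat\nu(\rho)\hat\nu(\rho)^*$ and integrate over
$y_k,y_{k-1},\dots,y_1$ in turn. This gives
$$ \E\sum_{\rho\ne1}d_\rho\|\hat\nu(\rho)\|_{HS}^2
=\sum_{\xi\in\mathcal A}\beta(\xi)^2\sum_{\rho\ne1}d_\rho^2\kappa_\rho^{W}
\le\sum_{\xi\in\mathcal A}\beta(\xi)^2R\le\delta . $$
By \eqref{eq:pl}, $\E\sum_x|\nu(x)-\nu(G)/n|\le\sqrt\delta$. The rest of the law has mass
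$\beta(\mathcal A^c)$, and adds at most that much to the distance. Finally, average over $\omega$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Write $H=\Z_2^d$. The case $t=0$ is clear. Take any sequence of triples $(G,k,t)$ with $t>0$,
$n\le2^d$ and $d\to\infty$. It suffices to find a subsequence along which
$\E D_G(t)\le\E D_H(t)+o(1)$. We pass to subsequences freely.

\emph{Case 1: $k-d$ is bounded above.} If $k-d\to-\infty$, or if $t/k$ is bounded, then
$D_H(t)\to1$ by Lemma \ref{lem:lower} and Proposition \ref{prop:beta}. Otherwise $k-d$ is bounded
and $t/k\to\infty$. The sign characters contribute to $\mu_t$ exactly the lift of the law of the
projected walk on $\Z_2^r$. By \eqref{eq:pl}, \eqref{eq:decay} and Proposition \ref{prop:r}, with
high probability
\begin{equation}\label{eq:proj}
D_G(t)\le D_{\Z_2^r}(t)+\sqrt n\,e^{-\gamma_0t}.
\end{equation}
The last term is $o(1)$. The projected generators are uniform and $\Z_2^r$ is a quotient of $H$,
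so $\E D_{\Z_2^r}(t)\le\E D_H(t)$.

\emph{Case 2: $k-d\to\infty$, and $t\to\infty$ or $\log k=o(d)$.} Fix $\delta\in(0,1)$. Since
$R\le2^d$, Lemma \ref{lem:upper} and Proposition \ref{prop:beta} give
$$ \E D_G(t)\le\Pb[2^d\beta(\xi)\ge1/\delta]+\sqrt\delta/2+o(1)
\le\Psi_d(t)+\delta+\sqrt\delta/2+o(1). $$
Apply Lemma \ref{lem:lower} to $H$, and let $\delta\to0$.

\emph{Case 3: $t\to t_0<\infty$, and $(\log k)/d$ is bounded away from $0$.} Put
$\pi_i=\Pb[\Poi(t_0)=i]$ and $\nu=\sum_{i\le k}\pi_iS_i/\binom ki$. With probability $1-o(1)$ no
letter is used twice. A uniform word with $i$ distinct letters is obtained by choosing a random
ordering of $[k]$ and random signs, and then listing a uniform set of size $i$ in that order. So,
up to $o(1)$ in $\ell^1$, the law $\mu_t$ is an average of measures distributed as $\nu$. By
convexity,
\begin{equation}\label{eq:short}
\E D_G(t)\le\frac1n\sum_x\E\big(1-n\nu(x)\big)_++o(1).
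\end{equation}
For $H$ this is an equality, as orderings and signs have no effect there.

There is a fixed $j\ge1$ such that $\binom ki/2^d$ tends to $0$ for $i<j$, to some
$\lambda\in(0,\infty]$ for $i=j$, and to $\infty$ for $i>j$. Let
$\lambda'=\lim\binom kj/n\ge\lambda$, and put
$$ \varphi(\lambda)=\E\Big(1-\sum_{i>j}\pi_i-\pi_jY_\lambda\Big)_+ . $$
For $i\ge1$ the variable $nS_i(x)/\binom ki$ has mean $1$, so the tail of the sum defining $\nu$
is uniformly small, and Proposition \ref{prop:short} may be applied term by term. Discarding the
terms with $i<j$ in \eqref{eq:short}, we get $\E D_G(t)\le\varphi(\lambda')+o(1)$. On $H$ these
terms vanish at all but $o(2^d)$ points, so $\E D_H(t)\to\varphi(\lambda)$. Poisson thinning gives
a coupling with $\E[Y_\lambda\mid Y_{\lambda'}]=Y_{\lambda'}$. So
$\varphi(\lambda')\le\varphi(\lambda)$ by Jensen's inequality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rigid}]
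Put $\ell=(\log2)/a=\lim(\log n)/k$, and take $t=ck$ with $c>0$ fixed. Then
$-k^{-1}\log\beta(\xi)\to h(p)$ in probability. If $c>c_a$, then $h(p)>\ell$, and
$\E D_G(t)\to0$ by Lemma \ref{lem:upper}. If $c<c_a$ and $r\sim\log_2n$, then
$2^r\beta(\xi)\to\infty$ in probability, and $D_G(t)\to1$ by Lemma \ref{lem:lower}.

Finally, suppose that the walk is undirected and that $r\le(1-\eps)\log_2n$ along a subsequence.
By continuity there is $c<c_a$ with
$$ h(p)>\max\{(1-\eps)\ell,\ \ell-p\log(4/3)\}. $$
With high probability $W\ge(p-o(1))k$, so $R\beta(\xi)\to0$ in probability. By Lemma
\ref{lem:upper}, eventually $\tau\le ck$ along this subsequence.
\end{proof}

\subsection{Cutoff}

Let $D_G^*(j)$ be the distance after $j$ discrete steps. By convexity and monotonicity,
\begin{equation}\label{eq:disc}
D_G(t)\le D_G^*(j)+\Pb[\Poi(t)<j].
\end{equation}
At most $(2k+1)^{2t}$ elements can be reached with at most $2t$ jumps. So if $\log k=o(\log n)$,
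then eventually
\begin{equation}\label{eq:count}
\tau\ge\frac{\log n}{4\log(2k+1)}\to\infty .
\end{equation}
By \eqref{eq:disc} and \eqref{eq:count}, the lower half of cutoff passes from continuous to
discrete time. For the discrete-time walk, only the upper half needs proof.

\begin{lem}\label{lem:critical}
Let $k\ge\frac54\log n$, and suppose that $s=k-r\to\infty$ and $s=o(k)$. Then the walk has cutoff
at $T=\frac k4\log(k/s)$, in continuous and in discrete time.
\end{lem}

\begin{proof}
At $t=(1-\eps)T$ we have $k\theta^2/s=(k/s)^\eps\to\infty$. So $D_G(t)\to1$ by Lemma
\ref{lem:lower} and Proposition \ref{prop:beta}.

Let $t\ge(1+\eps)T$. Since $t/k\to\infty$, by \eqref{eq:proj} it is enough to treat $\Z_2^r$. By
\eqref{eq:pl} and \eqref{eq:decay},
$$ 4\,\E D_{\Z_2^r}(t)^2\le\sum_{\chi\ne1}\E e^{-2t(1-|A_\chi|)}
\le2\cdot2^r\Big(\frac{1+e^{-4t/k}}2\Big)^k\le2^{1-s}\exp\big(s(s/k)^\eps\big)\to0 . $$
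This bound and \eqref{eq:proj} use the dynamics only through \eqref{eq:decay}, so they also hold
in discrete time.
\end{proof}

The last lemma uses Salez's principle \cite{Sa} that concentration of information and a spectral
gap imply cutoff.

\begin{lem}\label{lem:expander}
Let $n\to\infty$, $\frac54\log n\le k=O(\log n)$, and $k-r\ge\delta k$ for a fixed $\delta>0$.
Then the walk has cutoff at $\tau$, in continuous and in discrete time.
\end{lem}

\begin{proof}
With high probability the conclusion of part 3 of Proposition \ref{prop:r} holds. On that event,
suppose that the law at some time is at most $J/n$ at every point outside a set of mass $m$. By
\eqref{eq:pl} and \eqref{eq:decay}, the distance after a further time $s$, or $s$ further steps,
is at most
\begin{equation}\label{eq:finish}
m+\sqrt J\,e^{-\gamma s}.
\end{equation}
Taking $J=n$ at time $0$ shows that eventually $\tau\le k/\gamma$, and then $\E D_G(\tau)=1/2$.
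By \eqref{eq:count}, $\tau=\Omega(k/\log k)$. Put $w=k^{2/3}$, so that $w=o(\tau)$. By Proposition
\ref{prop:var}, $|F_t-\E F_t|<w$ with high probability, uniformly for $t\in[\tau/2,\tau]$. For
such $t$ there are two alternatives.
\begin{enumerate}
\item[(i)] $\E F_t\le\log n-2w$. Then with high probability $X_t$ lies in the set
$\{x:\mu_t(x)\ge e^w/n\}$, which has at most $e^{-w}n$ elements. So $\E D_G(t)=1-o(1)$.
\item[(ii)] $\E F_t>\log n-2w$. Then with high probability $\mu_t(X_t)\le e^{3w}/n$. By
\eqref{eq:finish}, $\E D_G(t+2w/\gamma)=o(1)$.
\end{enumerate}
Since $\E D_G(\tau)=1/2$, eventually (ii) holds at $t=\tau$ and (i) holds at $t=\tau-2w/\gamma$.
This gives cutoff in continuous time.

For discrete time, put $t=(1+\eps)\tau$ and $B=\{x:\mu_t(x)>2/n\}$. Then
$\mu_t(B)\le2D_G(t)\to0$ in probability. Write $\mu_t=\sum_j\pi_jq_j$, where $q_j$ is the law
after $j$ steps and $\pi_j=\Pb[\Poi(t)=j]$. The indices $j\le(1+2\eps)\tau$ with
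$\pi_j\ge k^{-2}$ have total weight $1-o(1)$. So one of them has $q_j(B)\le2\mu_t(B)$, while
$q_j\le2k^2/n$ outside $B$. By \eqref{eq:finish}, $D_G^*(\lfloor(1+3\eps)\tau\rfloor)\to0$ in
probability.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cutoff}]
If the $z_i$ do not generate $G$, then $D_G(t)\ge1/2$ for all $t$. So (c) implies (b). If $r>k$
they never generate $\Z_2^r$, and if $1\le r\le k$ they do so with probability
$\prod_{i=0}^{r-1}(1-2^{i-k})\le1-2^{r-1-k}$. So (b) implies (a).

Assume (a). Every subsequence has a further subsequence covered by Lemma \ref{lem:critical}, by
Lemma \ref{lem:expander}, or by Zhu's theorem as stated in the introduction. In each case there
is cutoff at a time asymptotic to $\tau$, in continuous and in discrete time.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:W}]
By Theorem \ref{thm:cutoff}, $t_G(\eps)/\tau\to1$ in probability. Theorem \ref{thm:main} then
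gives $\E D_{\Z_2^d}((1-\delta)\tau)\to1$ for every $\delta\in(0,1)$. So
$t_{\Z_2^d}(\eps')\ge(1-o(1))\tau$ with high probability. By \eqref{eq:disc} and
\eqref{eq:count}, the same holds in discrete time.
\end{proof}

\section{Concluding Remarks and Open Problems}

\begin{itemize}
\item Lemma \ref{lem:upper} gives an explicit bound inside the window. Let
$k/\log_2n\to a\in(1,\infty)$, fix a real $x$, and choose $t$ with $kh(p)=\log n+x\sqrt k$. Put
$V=\lim p(1-p)\log^2\frac{1-p}p$. The central limit theorem gives, for every group,
$$ \E D_G(t)\le\Pb[\mathcal N(0,V)>x]+o(1). $$
By Lemma \ref{lem:lower}, equality holds whenever $\log_2n-r(G)=o(\sqrt k)$.

\item The factor $(3/4)^W$ in Lemma \ref{lem:upper} comes from the random signs. We do not know
whether the ``only if'' part of Theorem \ref{thm:rigid} holds for the directed walk.

\item Can one take $\eps_d=0$ in Theorem \ref{thm:main}?

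\item The constant $\frac54$ in Theorem \ref{thm:cutoff} is not optimal. It cannot be taken below
$1/\log3$ while keeping condition (a), as the groups $\Z_3^m$ show. This leaves the following

\paragraph{Open Problem.} Fix any $c>0$, and let $k\ge c\log n$ and $\log k=o(\log n)$. Does the
walk have cutoff whenever $z_1,\dots,z_k$ generate $G$ with high probability?
\end{itemize}

\end{document}
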